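\documentclass[12pt]{amsart}
\usepackage{times,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\BH}{\mathbb H}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BT}{\mathbb T}
\newcommand{\Si}{S^2_{\infty}(\BH^3)}
\newcommand{\PI}{\partial_{\infty}}
\newcommand{\M}{\mathcal M}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title{Mean Convex Hulls Foliated by Least Area Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mean convex hull of a Jordan curve in $\Si$ can be foliated by least area planes which all span that curve. The curves are explicit quasicircles, the double logarithmic spirals. We find the exact amount of twisting at which they stop bounding a unique minimal surface, and we prove that beyond it their area minimizing surfaces form a circle. This disproves the folklore conjecture that no Jordan curve in $\Si$ bounds a one-parameter family of minimal surfaces, and also the Disjoint Planes Conjecture. In addition, we show that a quasi-Fuchsian limit set bounds either one or infinitely many area minimizing surfaces, while every $C^1$ curve bounds only finitely many.
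\end{abstract}

\maketitle

\section{Introduction}

We study the solutions of the asymptotic Plateau problem inside the mean convex hull of a curve. Coskunuzer [Co1] proved that an extreme curve either bounds a unique least area disk, or has a canonical {\em mean convex hull}, bounded by two extremal solutions and containing all the others. He obtained the same dichotomy for least area planes and for minimal planes spanning a Jordan curve in $\Si$, and applied it to quasi-Fuchsian manifolds ([Co1], Lemma 4.4, Theorem 4.5 and Corollary 4.6). The dichotomy does not say how much of the hull is occupied by solutions.

In this paper we sharpen its hyperbolic form. It is known that a Jordan curve can bound more than one least area plane [Co2], and infinitely many minimal surfaces [An2]. The strongest result we know is due to Huang, Lowe and Seppi [HLS], who constructed a quasicircle spanning uncountably many stable minimal disks. Two conjectures restrict what else can happen.

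\begin{itemize}
\item No Jordan curve in $\Si$ bounds a one-parameter family of minimal surfaces. This folklore conjecture is recorded as open in [HLS, \S 1.3].
\item Distinct least area planes are disjoint whenever their asymptotic curves bound disjoint open regions, in particular when they span the same Jordan curve. This is the Disjoint Planes Conjecture of [Co3].
\end{itemize}

Our main result disproves both. For $a>0$, consider the double spiral
$$\Gamma_a=\{\pm e^{(1+ia)t} \mid t\in\BR\}\cup\{0,\infty\}\subset \BC\cup\{\infty\}=\Si .$$
It is the image of the extended real line under the bi-Lipschitz map $w\mapsto w|w|^{ia}$. So it is a quasicircle, and it is real analytic except at two points. Lemma 4.1 defines a constant $a_*\approx 2.17966$.\\

\noindent\textbf{Theorem 4.4.} If $a\le a_*$, then $\Gamma_a$ bounds a unique minimal surface. If $a>a_*$, then all minimal surfaces spanning $\Gamma_a$ lie in the region $N$ between two disjoint least area planes $\Sigma^\pm$, and $N$ is foliated by area minimizing planes with asymptotic boundary $\Gamma_a$.\\

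We also find all the area minimizing solutions.\\

\noindent\textbf{Theorem 4.5.} For $a>a_*$, the space of area minimizing surfaces spanning $\Gamma_a$ is homeomorphic to a circle. It consists of $\Sigma^+$, $\Sigma^-$ and the leaves of two foliations of the interior of $N$ by planes. Every leaf of one foliation intersects every leaf of the other.\\

The construction behind these theorems needs only one symmetry of the curve. In particular, it applies to the limit set of every quasi-Fuchsian manifold.\\

\noindent\textbf{Theorem 3.3.} A Jordan curve in $\Si$ which is invariant under a loxodromic or parabolic isometry is spanned by either exactly one or infinitely many area minimizing surfaces.\\

Our last result shows that the singular points of $\Gamma_a$ cannot be removed. To our knowledge, finiteness was previously known for generic curves of class at least $C^3$ [Co4], [AM].\\

\noindent\textbf{Theorem 5.3.} Every $C^1$ Jordan curve in $\Si$ is spanned by only finitely many area minimizing surfaces, and they are pairwise disjoint.\\

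Section 2 collects the tools we need. Section 3 constructs solutions which pass from one invariant solution to another. Section 4 treats the spirals, and Section 5 treats $C^1$ curves. Section 6 discusses the origin of the methods and the scope of the results.

\section{Preliminaries}

Minimal surfaces are nonempty, properly immersed and without boundary. Translations along a geodesic count as loxodromic isometries. We treat area minimizing surfaces as boundaries of sets of locally finite perimeter. We write $P(E;O)$ for the perimeter of $E$ in $O$, and convergence of sets means $L^1_{loc}$ convergence.

\begin{defn}
The {\em defect} of $E$ in an open set $O$ is
$$\delta(E;O)=\sup\{P(E;O')-P(F;O') \mid E\sd F\Subset O'\Subset O,\ O' \mbox{ open}\}.$$
We call $E$ {\em minimizing in $O$} if $\delta(E;O)=0$, and {\em minimizing} if $\delta(E;\BH^3)=0$.
\end{defn}

Two standard inequalities will be used repeatedly [Gi]:
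\begin{gather}
P(E\cup F;O)+P(E\cap F;O)\le P(E;O)+P(F;O), \label{sub}\\
P(E;\Omega)\le P(F;\Omega)+\area(\partial\Omega\cap(E\sd F))+\delta(E;O). \label{cut}
\end{gather}
In \eqref{cut}, $\Omega\Subset O$ is a Lipschitz domain and the boundary term is taken in the sense of inner traces. It follows by replacing $E$ with $F$ inside $\Omega$.

\begin{lem} {\rm [Gi], [Si]}
A minimizing set has an open representative $E$ whose boundary, if nonempty, is a properly embedded minimal surface with $E$ locally on one side. Compact pieces of $\partial E$ minimize area among integral currents with the same boundary. If $E_j$ is minimizing in $O_j$ and the $O_j$ exhaust $\BH^3$, then a subsequence converges to a minimizing set, and the boundaries converge locally smoothly with multiplicity one.
\end{lem}

We always use this representative. If $\partial E$ is a plane, then it is in particular a {\em least area plane}: each of its subdisks has least area among disks with the same boundary.

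\begin{lem} {\rm [An1]}
A minimal surface $S\subset\BH^3$ lies in the convex hull of $\PI S$. In particular, $\PI S$ has more than two points.
\end{lem}

Let $\Gamma\subset\Si$ be a Jordan curve with complementary domains $D^\pm$. Let $V^\pm$ be the union of the open half-spaces whose closed ideal disks lie in $D^\pm$. These two sets are connected and disjoint, and the complement of their union is the convex hull $CH(\Gamma)$.

\begin{defn}
$\M(\Gamma)$ is the space of minimizing sets $E$ such that $V^+\subset E\subset \BH^3\setminus V^-$. An {\em area minimizing surface spanning $\Gamma$} is the boundary of such a set.
\end{defn}

Such a surface lies in $CH(\Gamma)$ and separates $V^+$ from $V^-$, so its asymptotic boundary is $\Gamma$. By Lemma 2.1, $\M(\Gamma)$ is a compact metrizable space.

\begin{lem}
{\rm (a)} If the $O_j\subset O$ are disjoint, then $\sum_j\delta(E;O_j)\le\delta(E;O)$.

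{\rm (b)} If $E_j\to E$, then $\delta(E;O)\le\liminf\delta(E_j;O)$.

{\rm (c)} Let $A$ and $B$ be minimizing and $O$ bounded. If $A\setminus F\Subset O$, then $P(F\cup A;O)\le P(F;O)$. If $F\setminus B\Subset O$, then $P(F\cap B;O)\le P(F;O)$. The same holds for $A=V^+$ and $B=\BH^3\setminus V^-$.
\end{lem}

\begin{proof}
For (a), make the modifications simultaneously. For (b), pass to a subsequence realizing the lower limit, and let $E\sd F\Subset O$. By the coarea formula there is a smooth $\Omega$ with $E\sd F\Subset\Omega\Subset O$ and $\area(\partial\Omega\cap(E_j\sd F))\to0$ along a further subsequence. Apply \eqref{cut} to $E_j$ and use the lower semicontinuity of perimeter.

For (c), combine \eqref{sub} with $P(A;O)\le P(F\cap A;O)$, and take complements for $B$. The set $V^+$ is a countable union of half-spaces, which are minimizing. So we may add them one at a time and pass to the limit, and likewise for $V^-$.
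\end{proof}

We will solve obstacle problems of the following kind. Let $F_-\subset F_+$ have locally finite perimeter, with $F_+\setminus F_-$ bounded. Call $E$ {\em admissible} if $F_-\subset E\subset F_+$. Among the admissible sets, minimize $P(E;O)$ for a bounded open $O\Supset F_+\setminus F_-$. Solutions exist by the direct method and do not depend on $O$. They are closed under limits and, by \eqref{sub}, under unions. Hence there is a {\em largest solution}.

The next lemma is the hull of [Co1] for area minimizing surfaces; see also [Co2]. We include a proof in our setting.

\begin{lem}
$\M(\Gamma)$ has a smallest and a largest element.
\end{lem}

\begin{proof}
Let $\Omega_j$ be balls exhausting $\BH^3$. Let $E_j$ be the largest solution for $F_+=\BH^3\setminus V^-$ and $F_-=V^+\cup(F_+\setminus\Omega_j)$. By Lemma 2.3(c), $E_j$ is minimizing in $\Omega_j$. If $E\in\M(\Gamma)$, the same lemma shows that $E_j\cup E$ is also a solution, so $E\subset E_j$. Thus any limit of the $E_j$ is the largest element. Exchanging the two sides gives the smallest one.
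\end{proof}

\section{Mean Convex Hulls of Symmetric Curves}

The aim of this section is to show that the gap between two neighboring invariant solutions always contains another solution. This solution looks like one of the two near one end of the orbits, and like the other near the opposite end.

Let $\{\varphi_t\}$ be a one-parameter group of loxodromic or parabolic isometries. We can write $\BH^3=Q\times\BR$, with $Q$ a plane, so that $\varphi_t(x,z)=(x,z+t)$. Exhaust $Q$ by concentric open disks $Q_R$, and put $T_R=Q_R\times\BR$. The tube $T_R$ accumulates in $\Si$ only at the fixed points of the group.

Let $\BT$ be either $\BR$ or $\BZ$. We call a set $E$ {\em invariant} if $\varphi_tE=E$ for all $t\in\BT$, and {\em monotone} if $\varphi_tE\subset E$ for all $t\ge0$ in $\BT$.

\begin{lem}
Two minimizing sets $E,F$ which agree outside $T_R$ are equal.
\end{lem}

\begin{proof}
By Lemma 2.2, every component of $\partial E$ leaves $\overline{T_R}$. So it shares an open piece with a component of $\partial F$, and coincides with it by analyticity. By symmetry $\partial E=\partial F$. Membership in each set changes exactly when this surface is crossed, so $E=F$.
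\end{proof}

\begin{lem}
Let $A\subsetneq B$ be invariant minimizing sets, with no invariant minimizing set strictly between them. Then there is a monotone minimizing set $E$ with $A\subset E\subset B$ such that, for $t\in\BT$,
$$\varphi_tE\to A \ \mbox{ as } t\to+\infty,\qquad \varphi_tE\to B \ \mbox{ as } t\to-\infty .$$
\end{lem}

\begin{proof}
Put $Z=\{z>0\}$ and $F_0=A\cup(B\cap Z)$. For $R,L>0$, let $U=T_R\cap\{|z|<L\}$, and let $E_{R,L}$ be the largest solution for
$$F_-=A\cup\big(B\cap(Z\setminus U)\big),\qquad F_+=A\cup\big(B\cap(Z\cup U)\big).$$
Thus the admissible sets are those between $A$ and $B$ which equal $F_0$ outside $U$. By Lemma 2.3(c), $E_{R,L}$ is minimizing in $U$. In the first two claims we write $E=E_{R,L}$.

\medskip
\noindent\textbf{Claim 1:} $E$ is monotone.

Both $F_-$ and $F_+$ are monotone. So for $0\le t\in\BT$, the sets $E\cup\varphi_tE$ and $\varphi_{-t}(E\cap\varphi_tE)$ are admissible. The second fact gives $P(E\cap\varphi_tE;O)\ge P(\varphi_tE;O)$ for large $O$. By \eqref{sub}, $E\cup\varphi_tE$ is then a solution, and so it is contained in $E$.

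\medskip
\noindent\textbf{Claim 2:} The defects of $E$ in $\{z>0\}$ and in $\{z<0\}$ are bounded by a constant $C_R$ independent of $L$.

Let $O=T_{R+1}\cap\{|z|<L+1\}$ and $C_R=2\area(Q_{R+1}\times\{0\})$. The sets $E_1=E\cup(B\setminus Z)$ and $E_2=E\cup(B\cap Z)$ arise by exchanging $E$ and $B$ across $\{z=0\}$. Hence
$$P(E_1;O)+P(E_2;O)\le P(E;O)+P(B;O)+C_R .$$
Since $E_2$ is admissible, $P(E_1;O)\le P(B;O)+C_R$. Now $E_1\sd B\subset U$ and $B$ is minimizing, so $\delta(E_1;\BH^3)\le C_R$. As $E=E_1$ in $Z$, we get $\delta(E;Z)\le C_R$. For the other half, exchange $E$ with $A$; this time $A\cup(E\cap Z)$ is the admissible set.

\medskip
Replacing $E_{R,L}$ by $F_0$ in a ball gives local perimeter bounds, uniform in $L$ and under the action of $\BT$. So a subsequence converges, as $L\to\infty$, to a set $E_R$. This set is monotone, lies between $A$ and $B$, and equals $F_0$ outside $T_R$. By Lemma 2.3(b), it is minimizing in $T_R$ and satisfies the bounds of Claim 2.

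\medskip
\noindent\textbf{Claim 3:} $\varphi_tE_R\to B$ as $t\to-\infty$, and $\varphi_tE_R\to A$ as $t\to+\infty$.

As $t\to-\infty$, the sets $\varphi_tE_R$ increase to a set $G$ which equals $B$ outside $T_R$. Given a bounded open set $O$, choose an integer $m$ such that the sets $\varphi_{jm}O$, $j\ge1$, are disjoint and lie in $Z$. Then
$$\sum_{j\ge1}\delta(\varphi_{-jm}E_R;O)=\sum_{j\ge1}\delta(E_R;\varphi_{jm}O)\le C_R .$$
The terms tend to zero, so $\delta(G;O)=0$ by Lemma 2.3(b). Thus $G$ is minimizing in all of $\BH^3$, and $G=B$ by Lemma 3.1. The other limit is found in the same way.

\medskip
Fix a ball $\Omega\subset B\setminus A$ and let $v(F)=\vol(F\cap\Omega)/\vol(\Omega)$. By Claim 3, we can replace $E_R$ with some $\varphi_nE_R$, $n\in\BZ$, so that
$$v(E_R)\ge 1/2\ge v(\varphi_1E_R).$$
This set is still minimizing in $T_R$. As $R\to\infty$, a subsequence converges to a monotone minimizing set $E$ between $A$ and $B$ which satisfies the same inequalities. The monotone limits of $\varphi_tE$ as $t\to\pm\infty$ are invariant minimizing sets, so each is $A$ or $B$. The limit at $+\infty$ has $v\le1/2$ and must be $A$. The limit at $-\infty$ has $v\ge1/2$ and must be $B$.
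\end{proof}

\begin{thm}
A Jordan curve $\Gamma\subset\Si$ which is invariant under a loxodromic or parabolic isometry is spanned by either exactly one or infinitely many area minimizing surfaces.
\end{thm}

\begin{proof}
By Lemma 2.4, $\M(\Gamma)$ is nonempty. Suppose it is finite with at least two elements. Some power of the isometry preserves $D^\pm$ and fixes every element. Write this power as $\varphi_1$ for a one-parameter group, and take $\BT=\BZ$. Let $A$ be the smallest element, and let $B$ be minimal among the others. Every minimizing set between $A$ and $B$ belongs to $\M(\Gamma)$, so none lies strictly between them. But Lemma 3.2 produces one.
\end{proof}

\subsection{Quasi-Fuchsian Manifolds}

Every covering transformation of a quasi-Fuchsian manifold preserves its limit set. So we obtain the following.

\begin{cor}
The limit set of a quasi-Fuchsian hyperbolic $3$-manifold is spanned by either exactly one or infinitely many area minimizing surfaces.
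\end{cor}

\section{Foliated Mean Convex Hulls}

We now turn to the spirals $\Gamma_a$. We first locate the hull and find the invariant solutions. Then we apply Lemma 3.2 with $\BT=\BR$.

In the upper half-space $\{(w,y)\mid w\in\BC,\ y>0\}$, put $w=e^{z+i\theta}\tanh r$ and $y=e^z/\cosh r$. The metric becomes $dr^2+\sinh^2 r\,d\theta^2+\cosh^2 r\,dz^2$. The screw motions $\varphi_t(r,\theta,z)=(r,\theta+at,z+t)$ preserve $\Gamma_a$. Let $K$ be their Killing field, and $\Pi:\BH^3\to Q$ the projection to the orbit space. On $Q$ we use the polar coordinates
$$\rho=\sinh r\cosh r,\qquad \psi=\theta-az .$$
The two arms of $\Gamma_a$ are $\psi=0$ and $\psi=\pi$, and we take $D^+=\{0<\psi<\pi\}$.

For a curve $\sigma\subset Q$, the area of $\Pi^{-1}(\sigma)\cap\{0<z<1\}$ is the length of $\sigma$ in the complete smooth metric
$$\hat g=(\cosh^2r+a^2\sinh^2r)\,dr^2+\rho^2d\psi^2=h(\rho)^2d\rho^2+\rho^2d\psi^2 .$$
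Here, with $q=\cosh2r=\sqrt{1+4\rho^2}$,
$$h=\beta\,\frac{\sqrt{q-k}}{q},\qquad \beta=\sqrt{\frac{a^2+1}{2}},\qquad k=\frac{a^2-1}{a^2+1}.$$
Note that $h(0)=1$ and $h=O(\rho^{-1/2})$ at infinity. By the first variation formula, the mean curvature vector of $\Pi^{-1}(\sigma)$ projects to a positive multiple of the curvature vector of $\sigma$. In particular, invariant minimal surfaces correspond to geodesics.

By Clairaut's relation, the geodesics are the lines through the origin and the rotations of the curves $\sigma_c=\{\rho\ge c,\ |\psi-\pi/2|=\psi_c(\rho)\}$, $c>0$, where
$$\psi_c(\rho)=\int_c^\rho\frac{c\,h(s)\,ds}{s\sqrt{s^2-c^2}}=\int_{\arcsin(c/\rho)}^{\pi/2}h\Big(\frac c{\sin\alpha}\Big)d\alpha .$$
The total angle swept by $\sigma_c$ is $\Theta(c)=2\psi_c(\infty)$. It tends to $\pi$ as $c\to0$, and to $0$ as $c\to\infty$.

\begin{lem}
There is $a_*>0$ with the following property. If $a\le a_*$, then $\Theta$ is strictly decreasing. If $a>a_*$, then there is $c_0>0$ such that $\Theta>\pi$ on $(0,c_0)$, $\Theta(c_0)=\pi$, and $\Theta$ is strictly decreasing on $[c_0,\infty)$.
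\end{lem}

\begin{proof}
Since $\rho h'(\rho)$ is bounded, we may differentiate the integral in $\alpha$. Put $q_c=\sqrt{1+4c^2}$ and substitute $q=q_cs$. This gives
$$\Theta'(c)=2\int_c^\infty\frac{h'(\rho)\,d\rho}{\sqrt{\rho^2-c^2}}=2\beta\,q_c^{-3/2}\,I(k/q_c),$$
where
$$I(\kappa)=\int_1^\infty\frac{(2\kappa-s)\,ds}{s^2\sqrt{(s-\kappa)(s^2-1)}},\qquad -1<\kappa<1 .$$
The function $I$ is strictly increasing, because
$$\frac{\partial}{\partial\kappa}\,\frac{2\kappa-s}{\sqrt{s-\kappa}}=\frac{3s-2\kappa}{2(s-\kappa)^{3/2}}>0 .$$
It is negative for $\kappa\le1/2$, and tends to $+\infty$ as $\kappa\to1$. So it has a unique zero $\kappa_*\in(1/2,1)$. Define $a_*=\sqrt{(1+\kappa_*)/(1-\kappa_*)}$.

If $a\le a_*$, then $k\le\kappa_*$ and $\Theta'<0$ on $(0,\infty)$. If $a>a_*$, then $\Theta'$ is positive for $q_c<k/\kappa_*$ and negative for $q_c>k/\kappa_*$. The limits of $\Theta$ at $0$ and $\infty$ give the conclusion.
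\end{proof}

\begin{rmk}
In terms of complete elliptic integrals of parameter $m=(1+\kappa)/2$, we have $I=\sqrt2\,(\mathbf K(m)-2\mathbf E(m))$. Its zero is $m\approx0.826115$, which gives $a_*\approx2.17966$. This is the value at which Wang [Wa] found that the helicoid loses stability. The numerical value is not used below.
\end{rmk}

Let $U_c=\{\rho>c,\ |\psi-\pi/2|<\psi_c(\rho)\}$. If $a>a_*$, put $U^+=U_{c_0}$. If $a\le a_*$, put $c_0=0$ and let $U^+$ be the open half-plane $\{0<\psi<\pi\}$. In both cases $U^+\subset\bigcup_{c>c_0}U_c$. Let $U^-$ be the rotation of $U^+$ by $\pi$, and define
$$N=\Pi^{-1}\big(Q\setminus(U^+\cup U^-)\big).$$
For $a\le a_*$, this is the helicoid over the line $\psi\in\{0,\pi\}$.

\begin{lem}
Every minimal surface $S$ with $\PI S\subset\Gamma_a$ lies in $N$.
\end{lem}

\begin{proof}
Let $X$ be the closure of $\Pi(S)$. By symmetry, it suffices to show that $X$ misses $U_{c_1}$ for each $c_1>c_0$. Choose $\lambda>1$ with $\lambda\Theta(c_1)<\pi$, and consider the barriers
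$$Y_c=\{\rho\ge c,\ |\psi-\pi/2|\le\lambda\psi_c(\rho)\},\qquad c\ge c_1 .$$
Each $\partial Y_c$ is smooth, being the image of $\sigma_c$ under a dilation of the angle.

Parametrize the branch $\psi>\pi/2$ of $\partial Y_c$ by arclength $s$, with $\rho$ increasing. Then
$$p(\rho):=\rho^2\frac{d\psi}{ds}=\frac{\lambda c\rho}{\sqrt{\rho^2+(\lambda^2-1)c^2}} .$$
Let $k_gn$ be the curvature vector, where $n$ is the unit normal pointing out of $Y_c$. As $\partial_\psi$ is a Killing field, $dp/ds=k_g\,\hat g(n,\partial_\psi)=k_g\,h\rho\,d\rho/ds$. So $k_g=p'(\rho)/(h\rho)>0$. By symmetry and continuity this holds on all of $\partial Y_c$.

The set $CH(\Gamma_a)$ is closed and invariant, and its slice $\{z=0\}$ accumulates at infinity only at $w=\pm1$. By Lemma 2.2, the part of $X$ in the sector $|\psi-\pi/2|\le\lambda\Theta(c_1)/2$ is therefore compact. All the $Y_c$ lie in this sector. Suppose that $X$ meets $U_{c_1}\subset Y_{c_1}$. Then there is a largest $c$ such that $X$ meets $Y_c$, and $X$ misses the interior of this $Y_c$.

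Choose $p_0\in\Pi^{-1}(X\cap Y_c)$. Let $d$ be the signed distance to $\Pi^{-1}(\partial Y_c)$, positive over the interior of $Y_c$, and let $f=d-\operatorname{dist}(p_0,\cdot)^4$. Since $k_g>0$, we have $\nabla f\ne0$ and $\dv(\nabla f/|\nabla f|)>0$ on a small closed ball $\Omega$ of radius $\eta$ about $p_0$.

There are translates $S_j=\varphi_{t_j}S$ containing points which converge to $p_0$. On $S_j\cap\partial\Omega$ we have $f\le-\eta^4$, while $f(p_0)=0$. So for large $j$, the restriction of $f$ to $S_j\cap\Omega$ has an interior maximum. As $S_j$ is minimal, at that point $\Delta_{S_j}f=|\nabla f|\dv(\nabla f/|\nabla f|)>0$, which is impossible.
\end{proof}

For $a>a_*$, let $\sigma^\pm=\partial U^\pm$ and $\Sigma^\pm=\Pi^{-1}(\sigma^\pm)$. These are two disjoint minimal planes. They bound the sets
$$A=\Pi^{-1}(U^+),\qquad B=\Pi^{-1}(Q\setminus\overline{U^-}).$$
We have $\inter N=\Pi^{-1}(\Lambda)$, where $\Lambda$ is the open region between $\sigma^+$ and $\sigma^-$. This region is star-shaped, and it has two cusps, around $\psi=0$ and $\psi=\pi$, of angular half-width
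\begin{equation}\label{cusp}
\varepsilon(\rho)=\pi/2-\psi_{c_0}(\rho)=O(\rho^{-3/2}).
\end{equation}

\begin{lem}
Let $a>a_*$. Then $A$ and $B$ are the smallest and the largest elements of $\M(\Gamma_a)$, and they are its only elements invariant under all $\varphi_t$.
\end{lem}

\begin{proof}
Let $E\in\M(\Gamma_a)$. By Lemma 4.2, $\partial E$ misses the connected sets $\Pi^{-1}(U^\pm)$, and these meet $V^\pm$ respectively. So $A\subset E\subset B$.

Suppose that $E$ is invariant. Then $\Pi(\partial E)$ is a disjoint union of complete geodesics in $\overline\Lambda$. Each of them minimizes length. Indeed, suppose that a subarc could be replaced by a shorter arc. Changing $\Pi(E)$ on the region enclosed modulo $2$ by the two arcs reduces its $\hat g$-perimeter. Making this change to $E$ in $\{0<z<L\}$ saves an area proportional to $L$, at a cost independent of $L$. This is impossible for large $L$.

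By \eqref{cusp}, the total angle of a non-radial geodesic in $\overline\Lambda$ is a multiple of $\pi$. If the angle exceeds $\pi$, take a compact subarc of angle exactly $\pi$. Its endpoints lie on a line through the origin. Reflection in this line gives a second geodesic arc with the same endpoints and length, so the complete geodesic does not minimize. If the angle equals $\pi$, then $c=c_0$ and the geodesic is $\sigma^+$ or $\sigma^-$.

The only radial geodesic in $\overline\Lambda$ is the line $\psi\in\{0,\pi\}$. To exclude it, write the length of $\sigma_c\cap\{\rho\le R\}$ as
$$\ell(c,R)=2c\,\psi_c(R)+2\int_c^Rh(\rho)\sqrt{1-c^2/\rho^2}\,d\rho .$$
The derivative of the last term in $c$ is $-2\psi_c(R)$, and $\ell(0,R)$ is the length of a diameter of $\{\rho\le R\}$. Hence
$$\lim_{R\to\infty}\big(\ell(c_0,R)-\ell(0,R)\big)=\int_0^{c_0}(\pi-\Theta(c))\,dc<0 .$$
The endpoints of $\sigma^+\cap\{\rho\le R\}$ are joined to those of the diameter by arcs of total length $2R\,\varepsilon(R)\to0$. So the line does not minimize.

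It follows that $\partial E\subset\Sigma^+\cup\Sigma^-$, and so $E$ is $A$ or $B$. The two extreme elements of Lemma 2.4 are invariant, since $\varphi_t$ preserves $\M(\Gamma_a)$ and its order. Thus at least one of $A,B$ belongs to $\M(\Gamma_a)$. Finally, the rotation $\theta\mapsto\theta+\pi$ followed by taking complements preserves $\M(\Gamma_a)$ and exchanges $A$ with $B$. So both belong to it.
\end{proof}

\begin{thm}
If $a\le a_*$, then $\Gamma_a$ bounds a unique minimal surface. If $a>a_*$, then all minimal surfaces spanning $\Gamma_a$ lie in the region $N$ between two disjoint least area planes $\Sigma^\pm$, and $N$ is foliated by area minimizing planes with asymptotic boundary $\Gamma_a$.
\end{thm}

\begin{proof}
If $a\le a_*$, Lemma 4.2 shows that the image of a minimal surface spanning $\Gamma_a$ is an open and closed subset of the helicoid. So it is the helicoid.

Let $a>a_*$. By Lemmas 4.2 and 4.3, only the foliation remains to be found. Lemma 3.2 applies to $A$ and $B$ with $\BT=\BR$. It gives a monotone $E\in\M(\Gamma_a)$. Let $\Sigma=\partial E$, with inner unit normal $\nu$. By Lemma 2.1, $\varphi_t\Sigma\to\Sigma^\pm$ locally smoothly as $t\to\pm\infty$.

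By monotonicity, the Jacobi field $\langle K,\nu\rangle$ is nonnegative. By the strong maximum principle, on each component of $\Sigma$ it is either positive or identically zero. In the second case the component is invariant. It then lies in both $\Sigma^+$ and $\Sigma^-$, which is absurd. So $\langle K,\nu\rangle>0$ everywhere.

Thus orbits cross $\Sigma$ transversally, always into $E$, and hence at most once. So $\Pi|_\Sigma$ is a diffeomorphism onto an open subset of $Q$. This subset lies in $\overline\Lambda$, hence in $\Lambda$. Conversely, a point of $\inter N$ lies in $\varphi_tE$ for very negative $t$, and outside it for large $t$. So its orbit meets $\Sigma$.

Therefore $\Sigma$ is a graph $z=u(x)$ over all of $\Lambda$, and in particular a properly embedded plane. The graphs $\varphi_t\Sigma=\{z=u+t\}$ foliate $\inter N$ and converge to the two boundary leaves $\Sigma^\pm$. All of them are area minimizing and span $\Gamma_a$.
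\end{proof}

\begin{rmk}
For $a>a_*$, $N$ is exactly the union of the minimal planes spanning $\Gamma_a$, and also exactly the union of the least area planes. So the hulls of Lemma 4.4 and Theorem 4.5 in [Co1] both equal $N$.
\end{rmk}

The isometry $\iota(r,\theta,z)=(r,\pi-\theta,-z)$ acts on $Q$ by $\psi\mapsto\pi-\psi$. It preserves $\Gamma_a$, $A$ and $B$, and $\iota\varphi_t=\varphi_{-t}\iota$. So $E'=\iota E$ gives a second foliation of $N$.

\begin{thm}
For $a>a_*$, the space of area minimizing surfaces spanning $\Gamma_a$ is homeomorphic to a circle. It consists of $\Sigma^+$, $\Sigma^-$ and the leaves of two foliations of the interior of $N$ by planes. Every leaf of one foliation intersects every leaf of the other.
\end{thm}

\begin{proof}
Let $\xi$ be the field on $N$ formed by the inner unit normals of the sets $A$, $B$ and $\varphi_tE$. Define $\xi'$ in the same way from $E'$. Both fields are invariant, and they are continuous on $N$ by Lemma 2.1. In $\inter N$ they are divergence free, as the leaves are minimal, and
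\begin{equation}\label{signs}
\langle\xi,K\rangle>0>\langle\xi',K\rangle .
\end{equation}
Fix $F\in\M(\Gamma_a)$, with inner normal $\nu_F$, and put
$$J(\Omega)=\int_{\partial F\cap\Omega}\big(1-\langle\xi,\nu_F\rangle\big).$$

\noindent\textbf{Claim 1:} Let $G$ be $A$, $B$ or $E$, and let $m(s)=\area(\{z=s\}\cap(F\sd G))$. Then $m$ is bounded, and $J(\{s<z<t\})\le2m(s)+2m(t)$ for almost all $s<t$.

The area element of $\{z=s\}$ is $\sinh r\,dr\,d\psi$, and $\varepsilon=O(e^{-3r})$. So $m(s)\le\area(N\cap\{z=0\})<\infty$.

Let $\Omega=\{\rho<R,\ s<z<t\}$. The function $f=(\chi_F-\chi_G)\chi_\Omega$ vanishes outside $N$, and $\int\langle\xi,Df\rangle=0$. To see this, push $f$ into $\inter N$ by the flow of an inward pointing field, apply the divergence theorem, and use the continuity of $\xi$. Since $\xi$ is the inner normal along $\partial G$, we get
$$\int_{\partial F\cap\Omega}\langle\xi,\nu_F\rangle\ge P(G;\Omega)-\area(\partial\Omega\cap(F\sd G)).$$
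Together with \eqref{cut}, this gives $J(\Omega)\le2\area(\partial\Omega\cap(F\sd G))$. The part of $\partial\Omega\cap N$ in $\{\rho=R\}$ has area $4R\,\varepsilon(R)(t-s)$. It tends to $0$ as $R\to\infty$, and the claim follows.

\medskip
\noindent\textbf{Claim 2:} As $t\to+\infty$, and as $t\to-\infty$, $\varphi_tF$ converges to $A$ or to $B$.

By Claim 1, $J(\BH^3)<\infty$. By symmetry, the corresponding integral for $\xi'$ is finite too. Let $F_\infty$ be a limit of $\varphi_{t_j}F$ with $|t_j|\to\infty$. The tails of both integrals tend to zero, so the inner normal of $F_\infty$ equals both $\xi$ and $\xi'$. By \eqref{signs}, $\partial F_\infty$ misses $\inter N$, so $F_\infty$ is $A$ or $B$. The path $t\mapsto\varphi_tF$ is continuous in the compact space $\M(\Gamma_a)$, so its set of limit points at each end is connected. This proves the claim.

\medskip
One of the sets $A,B,E,E'$ has the same two limits as $F$. Call it $G$. After applying $\iota$ if necessary, we may assume $G\ne E'$. Since $N\cap\{0<z<1\}$ has finite volume,
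$$\int_s^{s+1}m=\vol\big((\varphi_{-s}F\sd\varphi_{-s}G)\cap\{0<z<1\}\big)\to0\quad\mbox{as } s\to\pm\infty .$$
Now Claim 1 gives $J(\BH^3)=0$, that is, $\nu_F=\xi$ along $\partial F$.

If $F\ne A,B$, then $\partial F\cap\inter N$ is nonempty and tangent to the first foliation, so it is a union of leaves. By \eqref{signs}, orbits cross it only into $F$. So there is just one leaf, and $F=\varphi_tE$ for some $t$. We conclude that
$$\M(\Gamma_a)=\{A,B\}\cup\{\varphi_tE\}_{t\in\BR}\cup\{\varphi_tE'\}_{t\in\BR}.$$
The two families are disjoint open arcs joining $A$ to $B$, so this space is a circle.

Finally, $\Sigma$ is closed and misses $\partial N$, with $\Sigma^+\subset E$ and $\Sigma^-\cap\overline E=\emptyset$. Hence $u\to-\infty$ along $\sigma^+$ and $u\to+\infty$ along $\sigma^-$. The plane $\iota\Sigma$ is the graph of $u'=-u\circ\iota$, which has the opposite limits. So $u-u'$ takes every real value on $\Lambda$, and any two leaves of different families meet.
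\end{proof}

\section{Finiteness for Smooth Curves}

In this section, $\Gamma\subset\BC$ is a regular $C^1$ Jordan curve, and we work in the upper half-space. Here the solutions approach each other quickly at infinity. We use this first to order them, and then to rule out accumulation.

A point $(w,y)\in CH(\Gamma)$ satisfies $\operatorname{dist}(w,\Gamma)\le y$. As $\Gamma$ has finite length, the part of $CH(\Gamma)$ with $2^{-j-1}\le y\le2^{-j}$ is covered by $O(2^j)$ hyperbolic unit balls. A minimizing boundary has uniformly bounded area in each of them. So
\begin{equation}\label{int}
\int_{\partial E}y^{3/2}<\infty\qquad\mbox{for all } E\in\M(\Gamma).
\end{equation}

Let $(w_j,y_j)\in CH(\Gamma)$ with $y_j\to0$, and let $g_j(w,y)=(w-w_j,y)/y_j$. Since $\Gamma$ is $C^1$, along a subsequence the domains $g_jD^\pm$ converge to complementary half-planes. Compact subsets of the two open half-spaces above them eventually lie in $g_jV^\pm$. So for any $E_j\in\M(\Gamma)$, the surfaces $g_j\partial E_j$ converge smoothly to one and the same vertical plane, by Lemma 2.1.

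Consequently, the following hold as $y\to0$ on $\Sigma=\partial E$, uniformly for $E,F\in\M(\Gamma)$. The second fundamental form $\mathrm{II}$ of $\Sigma$ and its derivatives tend to zero, and the tangent planes become vertical. Outside a compact set, $\partial F$ is the normal graph over $\Sigma$ of a function which tends to zero with all its derivatives, and $E\sd F$ is the region between $\Sigma$ and this graph.

Let $H(u)$ be the mean curvature of the graph of $u$ over $\Sigma$, taken along the outer normal of $E$. We choose its sign so that
$$DH(0)=\mathcal L=\Delta+|\mathrm{II}|^2-2 .$$

\begin{lem}
For all sufficiently small $\eta,\epsilon>0$ the following holds on $\Sigma\cap\{y\le\eta\}$. Let $\|u\|_{C^2}<\epsilon$, and let $\mathcal L'$ be $DH(u)$ or $\int_0^1DH(su)\,ds$. Suppose that $\mathcal L'v=0$ and that $v\to0$ at infinity. Then $|v|\le Cy^{3/2}$ for some $C$. If also $v\ge0$ on $\{y=\eta\}$, then $v\ge0$.
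\end{lem}

\begin{proof}
On a vertical plane, $(\Delta-2)y^{3/2}=-\frac54y^{3/2}$. The coefficients of $\mathcal L'-\mathcal L$ are $O(\epsilon)$, and the first two covariant derivatives of $y^{3/2}$ on $\Sigma$ are $O(y^{3/2})$. So for small $\eta$ and $\epsilon$, the operator $\mathcal L'$ is elliptic, its zeroth order coefficient is negative, and $\mathcal L'y^{3/2}<0$. Apply the maximum principle to $Cy^{3/2}\pm v$ and to $v$.
\end{proof}

If $H(u)=0$ and $u\to0$ in $C^2$ at infinity, we may take $v=u$. By \eqref{int}, the region between $\Sigma$ and the graph of $u$ then has finite volume.

We will use finite volume as follows. If $\vol(E\sd G)<\infty$, the coarea formula gives balls $\Omega_j$ exhausting $\BH^3$ with $\area(\partial\Omega_j\cap(E\sd G))\to0$. For a minimizing set $E$ and any such balls,
\begin{equation}\label{crit}
P(G;\Omega_j)\le P(E;\Omega_j)+o(1)\quad\Longrightarrow\quad G \mbox{ is minimizing}.
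\end{equation}
Indeed, a compact modification of $G$ with smaller perimeter would contradict \eqref{cut} for $E$ and large $j$.

\begin{lem}
The elements of $\M(\Gamma)$ are totally ordered by inclusion, and their boundaries are connected and pairwise disjoint.
\end{lem}

\begin{proof}
Let $S$ be a component of $\partial E$. It is noncompact by Lemma 2.2. By the rescaling above, through a point of $S$ with small $y$ there is a segment from $V^+$ to $V^-$ which meets $\partial E$ only at that point, transversally. So $S$ separates $V^+$ from $V^-$. Any other component does too, and would have to meet the same segment. Hence $\partial E$ is connected.

Let $E,F\in\M(\Gamma)$, and choose balls $\Omega_j$ as above for $E\sd F$. By \eqref{cut}, $P(F;\Omega_j)\le P(E\cup F;\Omega_j)+o(1)$. By \eqref{sub}, it follows that $P(E\cap F;\Omega_j)\le P(E;\Omega_j)+o(1)$. So $E\cap F\in\M(\Gamma)$ by \eqref{crit}.

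Two nested elements whose boundaries touch are equal, by connectedness and the strong maximum principle. Since $\partial(E\cap F)\subset\partial E\cup\partial F$, the set $E\cap F$ equals $E$ or $F$. Both remaining assertions follow.
\end{proof}

\begin{thm}
Every $C^1$ Jordan curve $\Gamma\subset\Si$ is spanned by only finitely many area minimizing surfaces, and they are pairwise disjoint.
\end{thm}

\begin{proof}
Suppose that $\M(\Gamma)$ is infinite. Its non-isolated points form a nonempty compact totally ordered set. Let $E$ be the largest of them, and let $\Sigma=\partial E$.

Fix $0<\alpha<1$. Let $X^k$ be the space of $C^{k,\alpha}$ functions on $\Sigma$ whose norms on unit balls tend to zero at infinity. The surface $\Sigma$ has bounded geometry and a uniform tubular neighborhood. The quantity $H(u)$ is a fixed analytic function of $u,\nabla u,\nabla^2u,\mathrm{II}$ and $\nabla\mathrm{II}$. So $H$ is a real analytic map from a neighborhood of $0\in X^2$ to $X^0$. By the maximum principle and Schauder estimates, $\Delta-2:X^2\to X^0$ is an isomorphism. Multiplication by $|\mathrm{II}|^2$ is compact, so $\mathcal L$ is Fredholm of index $0$.

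Take $F_j\to E$ with $F_j\ne E$. By Lemma 2.1 and the uniformity at infinity, $\partial F_j$ is the graph of a function $u_j$ for large $j$, and $u_j\to0$ in $X^2$. By Lemma 5.2, each $u_j$ has one sign. Since $\mathcal L(u_j/\|u_j\|)\to0$ and $\mathcal L$ is Fredholm, a subsequence of $u_j/\|u_j\|$ converges to a nonzero element of $\ker\mathcal L$ which does not change sign. So $\ker\mathcal L$ contains a function $v>0$.

For any $v'\in\ker\mathcal L$, let $\mu$ be the maximum of $v'/v$ on the compact set $\Sigma\cap\{y\ge\eta\}$. By Lemma 5.1, $\mu v-v'\ge0$ on all of $\Sigma$. It vanishes somewhere, so it vanishes identically. Thus $\ker\mathcal L=\BR v$.

The Lyapunov--Schmidt reduction now gives an analytic arc $u_t\in X^2$, with $u_0=0$ and $\dot u_0=v$, and a real analytic function $b(t)$. The zeros of $H$ near $0$ are exactly the $u_t$ with $b(t)=0$. The surfaces $\partial F_j$ give zeros of $b$ accumulating at $0$, so $b\equiv0$.

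For small $|t|$, we have $DH(u_t)\dot u_t=0$, and $\dot u_t>0$ on $\{y\ge\eta\}$. By Lemma 5.1 and the strong maximum principle, $\dot u_t>0$ everywhere. So the minimal graphs of the $u_t$ foliate the region they sweep out, and their unit normal field is divergence free.

For small $t>0$, let $E_t\supsetneq E$ be the set bounded by the graph of $u_t$. Then $E_t\setminus E$ has finite volume, and the divergence theorem gives
$$P(E_t;\Omega_j)\le P(E;\Omega_j)+\area(\partial\Omega_j\cap(E_t\setminus E)).$$
By \eqref{crit}, $E_t$ is minimizing. Its boundary stays within bounded distance of $\Sigma$, so $E_t\in\M(\Gamma)$ by Lemma 2.2. These sets are non-isolated and strictly larger than $E$, contrary to the choice of $E$. Disjointness was proved in Lemma 5.2.
\end{proof}

\section{Concluding Remarks}

The idea of filling a gap between periodic minimizers by heteroclinic ones goes back to Morse [Mo] for geodesics, and to Bangert [Ba] for variational problems on tori. Lemma 3.2 is a version for minimizing boundaries in $\BH^3$, where the orbit space is not compact and the cross section of the gap may have infinite area. The leaves in Theorem 4.4 are Killing graphs with infinite boundary values, in the spirit of Jenkins and Serrin [JS]. Similar transitions in twisted soap films in $\BR^3$ were studied, through an approximate model, in [MAGP].

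The reduction of invariant minimal surfaces to geodesics is due to Hsiang and Lawson [HsL]. The helicoidal minimal surfaces of $\BH^3$ were described by Ripoll [Ri], and foliations by invariant surfaces appear in [Ri] and [GKRB]. The interior leaves of our foliations are not invariant, and they all have the same asymptotic boundary. Wang [Wa] proved that the helicoid is stable up to $a\approx2.17966$. Theorem 4.4 shows that in this range it is the only minimal surface spanning $\Gamma_a$, and hence it is area minimizing.

The rescaling in Section 5 is that of Hardt and Lin [HL]. The continuation argument is due to Tomi [To] for the classical Plateau problem, and Anderson [An2] proved a finiteness theorem for closed surfaces in quasi-Fuchsian manifolds. For compact extreme curves, Meeks and Yau [MY] showed that least area disks with the same boundary have disjoint interiors. Theorems 4.5 and 5.3 show that, for area minimizing surfaces in $\BH^3$, this property holds for $C^1$ curves and fails for bi-Lipschitz ones.

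All our results concern the hyperbolic form of the hull theorem. The foliations rely on a noncompact one-parameter group of symmetries, which a Jordan curve in $\BR^3$ cannot have. We do not decide whether the hull of an extreme Jordan curve in $\BR^3$ can be foliated by least area disks. We also leave open whether a smooth Jordan curve in $\Si$ can bound a one-parameter family of minimal surfaces which are not area minimizing.

\begin{thebibliography}{MAGP}

\bibitem[AM]{AM} S. Alexakis and R. Mazzeo, {\em Renormalized area and properly embedded minimal surfaces in hyperbolic 3-manifolds}, Comm. Math. Phys. {\bf 297}, (2010) 621--651.

\bibitem[An1]{An1} M. Anderson, {\em Complete minimal varieties in hyperbolic space}, Invent. Math. {\bf 69}, (1982) 477--494.

\bibitem[An2]{An2} M. Anderson, {\em Complete minimal hypersurfaces in hyperbolic n-manifolds}, Comment. Math. Helv. {\bf 58}, (1983) 264--290.

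\bibitem[Ba]{Ba} V. Bangert, {\em On minimal laminations of the torus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 6}, (1989) 95--138.

\bibitem[Co1]{Co1} B. Coskunuzer, {\em Mean convex hulls and least area disks spanning extreme curves}, arXiv:math/0412529.

\bibitem[Co2]{Co2} B. Coskunuzer, {\em On the number of solutions to the asymptotic Plateau problem}, arXiv:math/0505593.

\bibitem[Co3]{Co3} B. Coskunuzer, {\em Number of least area planes in Gromov hyperbolic 3-spaces}, arXiv:0805.1978.

\bibitem[Co4]{Co4} B. Coskunuzer, {\em Minimal planes in hyperbolic space}, Comm. Anal. Geom. {\bf 12}, (2004) 821--836.

\bibitem[Gi]{Gi} E. Giusti, {\em Minimal surfaces and functions of bounded variation}, Birkh\"auser, Boston, (1984).

\bibitem[GKRB]{GKRB} M.P. Gomes, P.K. Klaser, J.B. Ripoll and L.P. Bonorino, {\em Invariant solutions for the asymptotic Plateau problem in $\BH^3$}, arXiv:2607.07986.

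\bibitem[HL]{HL} R. Hardt and F.H. Lin, {\em Regularity at infinity for area-minimizing hypersurfaces in hyperbolic space}, Invent. Math. {\bf 88}, (1987) 217--224.

\bibitem[HsL]{HsL} W.Y. Hsiang and H.B. Lawson, {\em Minimal submanifolds of low cohomogeneity}, J. Differential Geom. {\bf 5}, (1971) 1--38.

\bibitem[HLS]{HLS} Z. Huang, B. Lowe and A. Seppi, {\em Uniqueness and non-uniqueness for the asymptotic Plateau problem in hyperbolic space}, arXiv:2309.00599.

\bibitem[JS]{JS} H. Jenkins and J. Serrin, {\em Variational problems of minimal surface type II}, Arch. Rational Mech. Anal. {\bf 21}, (1966) 321--342.

\bibitem[MAGP]{MAGP} T. Machon, G.P. Alexander, R.E. Goldstein and A.I. Pesci, {\em Instabilities and solitons in minimal strips}, Phys. Rev. Lett. {\bf 117}, (2016) 017801.

\bibitem[MY]{MY} W. Meeks and S.T. Yau, {\em The classical Plateau problem and the topology of three-dimensional manifolds}, Topology {\bf 21}, (1982) 409--442.

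\bibitem[Mo]{Mo} M. Morse, {\em A fundamental class of geodesics on any closed surface of genus greater than one}, Trans. AMS {\bf 26}, (1924) 25--60.

\bibitem[Ri]{Ri} J. Ripoll, {\em Helicoidal minimal surfaces in hyperbolic space}, Nagoya Math. J. {\bf 114}, (1989) 65--75.

\bibitem[Si]{Si} L. Simon, {\em Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. {\bf 3}, Canberra, (1983).

\bibitem[To]{To} F. Tomi, {\em On the local uniqueness of the problem of least area}, Arch. Rational Mech. Anal. {\bf 52}, (1973) 312--318.

\bibitem[Wa]{Wa} B. Wang, {\em Stability of helicoids in hyperbolic three-dimensional space}, arXiv:1502.04764.

\end{thebibliography}
\end{document}
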